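\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^9}
\newcommand{\Cl}{\mathcal C}
\newcommand{\As}{\mathcal A}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title[Isolated singularities and radial rigidity]{Isolated singularities and radial rigidity\\ for stable solutions in dimension ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular set of a stable solution of $-\Delta u=f(u)$ in
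dimension ten is discrete, for every nonnegative, nondecreasing and convex
$f\in C^1$. The solution is asymptotically radial at each singular point. In
particular, extremal solutions in convex domains of $\R^{10}$ have finitely many
singularities. We also prove that entire stable solutions of subpolynomial growth
in $\R^{10}$ are radial. Discreteness and radial symmetry both fail in dimension
eleven.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\Omega\subset\R^n$ be a domain, and let $\Cl$ be the class of functions
$f\in C^1(\R)$ that are nonnegative, nondecreasing and convex. We call
$u\in C^2(\Omega)$ a \emph{classical stable solution} if, for some $f\in\Cl$,
\begin{equation}\label{eq:main}
  -\Delta u=f(u)\quad\text{in }\Omega
\end{equation}
and the second variation of the energy is nonnegative:
\begin{equation}\label{eq:stable}
  \int_\Omega\bigl(|\nabla\phi|^2-f'(u)\phi^2\bigr)\dd x\ge0
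  \qquad\text{for all }\phi\in C_c^\infty(\Omega).
\end{equation}
Since $f$ is allowed to vary, this class is invariant under
$u\mapsto A^{-1}(u(x_0+r\,\cdot)-b)$ for $A,r>0$ and $b\in\R$. A \emph{weak
stable solution} is a function $u\in H^1_{\rm loc}(\Omega)$ with
$f(u),f'(u)\in L^1_{\rm loc}(\Omega)$ that satisfies \eqref{eq:main} in
distributions, together with \eqref{eq:stable}. The \emph{singular set}
$\Sigma(u)$ consists of the points of $\Omega$ that have no neighborhood on which
$u$ is essentially bounded. A weak solution is of class $C^2$ outside
$\Sigma(u)$.

The main example comes from the Gelfand problem in a smooth bounded domain,
\begin{equation}\label{eq:gelfand}
  -\Delta u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
where $f\in\Cl$, $f(0)>0$ and $f(s)/s\to\infty$ as $s\to\infty$. For $\lambda$
below a critical value $\lambda^*$, the minimal solutions $u_\lambda$ are
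classical and stable. As $\lambda\uparrow\lambda^*$ they increase in $L^1$ to the
\emph{extremal solution} $u^*$; see \cite{BV,Dup}. Joseph and Lundgren \cite{JL}
and Crandall and Rabinowitz \cite{CR} identified ten as the first dimension in
which $u^*$ can be unbounded for the model nonlinearities. Brezis \cite{Brezis}
asked whether the same threshold holds for every $f$.

After the work of Nedev \cite{Nedev}, Cabr\'e and Capella \cite{CC}, Cabr\'e
\cite{Cabre} and Villegas \cite{Villegas}, the question was answered by Cabr\'e,
Figalli, Ros-Oton and Serra \cite{CFRS}: there are no singularities when $n\le9$.
In dimension ten, Peng, Zhang and Zhou \cite{PZZ} obtained a $BMO$ bound, which
Figalli and Mayboroda found independently (see \cite{Survey}). Huang, Zhou and
Zou \cite{HZZ} have extended the interior estimates to sign-changing
nonlinearities. Singularities do occur in dimension ten. The basic example is
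$-2\log|x|$, and by \cite{Sing} every smooth bounded convex domain of dimension
at least ten carries a singular extremal solution for a suitable nonlinearity.

The remaining problem is the size of the singular set. By analogy with Federer's
theorem for minimizing hypersurfaces \cite{Federer}, one is led to the following
question.
\begin{quote}\itshape
For an arbitrary $f\in\Cl$, are the singularities of a stable solution isolated
when $n=10$, and of Hausdorff dimension at most $n-10$ when $n\ge11$?
\end{quote}

For $f(u)=e^u$, Wang \cite{Wang} proved the bound $n-10$. D\'avila, Dupaigne and
Farina \cite{DDF} proved a dimension bound for powers. These results use the exact
scaling of the equation. For general convex $f$, Figalli and Franceschini
\cite{FF} proved an $\varepsilon$-regularity theorem that is uniform in $f$. They
deduced dimension bounds that depend on the behavior of $f$ at infinity. To our
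knowledge, for general $f$ it was not known even that $\Sigma(u)$ has dimension
zero in $\R^{10}$. This paper settles the case $n=10$. The case $n\ge11$ is not
treated.

\subsection{Main results}

The first theorem concerns arbitrary limits of classical stable solutions, and
the nonlinearity may change along the sequence. We write $U_y(r)$ for the mean of
$u$ over $\partial B_r(y)$.

\begin{theorem}\label{thm:isolated}
Let $\Omega\subset\R^{10}$, and let $u$ be a limit in $L^1_{\rm loc}(\Omega)$ of
classical stable solutions $u_k$ with nonlinearities $f_k\in\Cl$. Then:
\begin{enumerate}
\item[\textup{(i)}] The set $\Sigma(u)$ has no accumulation point in $\Omega$.
\item[\textup{(ii)}] Let $y\in\Sigma(u)$ and $\delta>0$. There are $r,K>0$ such
that, for almost every $x\in B_r(y)$,
\[
  |\nabla u(x)|\le\frac{K}{|x-y|},\qquad
  \Bigl|\nabla u(x)-U_y'(|x-y|)\frac{x-y}{|x-y|}\Bigr|
  \le\delta\,\bigl|U_y'(|x-y|)\bigr|.
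\]
\end{enumerate}
\end{theorem}

Extremal solutions are such limits by definition, and weak stable solutions are
such limits locally.

\begin{corollary}\label{cor:extremal}
In dimension ten, the conclusions of Theorem~\ref{thm:isolated} hold for every
weak stable solution with $f\in\Cl$, and for the extremal solution $u^*$ of
\eqref{eq:gelfand}. If $\Omega$ is convex, then $\Sigma(u^*)$ is finite.
\end{corollary}

For nonconvex $\Omega$ we make no claim about accumulation at $\partial\Omega$.

Our second theorem is the counterpart at infinity. For $n\le10$, Dupaigne and
Farina \cite{DF} showed that entire stable solutions with $f\ge0$ that are
bounded below are constant; see also \cite{PZZ}. In $\R^{10}$ there are
nonconstant solutions with logarithmic growth. We show that they, and all
solutions of subpolynomial growth, are radial.

\begin{theorem}\label{thm:entire}
Let $u$ be a classical stable solution in $\R^{10}$ such that
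\begin{equation}\label{eq:growth}
  \liminf_{R\to\infty}R^{-\alpha}\fint_{B_R}|u|\dd x=0
  \qquad\text{for every }\alpha>0.
\end{equation}
Then $u$ is radially symmetric about some point.
\end{theorem}

Farina \cite{Farina} proved that $-\Delta u=e^u$ has no entire stable solution
for $2\le n\le9$. For this equation \eqref{eq:growth} is automatic, so the next
dimension is classified as well.

\begin{corollary}\label{cor:liouville}
Every classical stable solution of $-\Delta u=e^u$ in $\R^{10}$ is radially
symmetric about some point.
\end{corollary}

Proposition~\ref{prop:eleven} shows that both theorems fail in dimension eleven.

\subsection{Strategy of the proofs and organization of the paper}

The plan has parallels in the work of Long and Zhou \cite{LZ} on the one-phase
Bernoulli problem. They trap a scale-invariant energy between two distant scales
to identify the limits at intermediate scales. They also control a solution at
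all scales around one fixed center, using translation Jacobi fields and errors
that are superlinear in the excess. Our argument resembles the first idea and
draws loosely on the second, in the setting of \eqref{eq:main},
where neither a Weiss formula nor a scaling symmetry is available. No theorem of
\cite{LZ} is used.

\step{1. Energy pinning and a wave equation.}
Write $x=e^t\theta$. The test function $|x|^{-4}x\cdot\nabla u$ of \cite{CFRS} is
critical in dimension ten, and it makes the scaled energy almost monotone. Near a
singular point this energy cannot decay geometrically. It is therefore trapped
between two constants over arbitrarily long ranges of scales.

On such a range the test function is almost a null vector of the stability form.
Our main observation is that every limit $v$ then solves, in addition to an
equation of the form \eqref{eq:main}, the wave equation
\[
  3v_{tt}=\Delta_\theta v\qquad\text{on }\R\times\Sp.
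\]
Together the two equations give an ordinary differential equation on every ray. A
topological argument finds a ray along which $\nabla_\theta v$ vanishes. On that
ray a Lyapunov function forces the limiting nonlinearity to be exponential, and
then $v=-2\log|x|$ (Proposition~\ref{prop:rigid}).

\step{2. Persistence of symmetry at a fixed center.}
This gives one good scale. At smaller scales a general $f$ need not resemble an
exponential, so the first argument cannot be repeated. We show instead that
approximate radial symmetry persists (Lemma~\ref{lem:apriori}).

The translation Jacobi field controls the first spherical harmonics, and the
dilation field is a barrier for the higher ones. This barrier has no room to
spare where $f$ is constant. By convexity, however, the nonlinear error is
dominated by the very quantity that measures the room available. A continuity
argument in the boundary data then gives the estimate at every smaller scale.

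\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:pinning} identifies the pinned limits.
Section~\ref{sec:persistence} proves the persistence estimate.
Section~\ref{sec:proofs} contains the proofs of the results stated above, and
Section~\ref{sec:examples} discusses sharpness.

\section{\bf Energy pinning and the logarithmic profile}\label{sec:pinning}

From now until Section~\ref{sec:examples} we take $n=10$. Constants $C,c>0$ are
universal unless stated otherwise. In the coordinates $x=e^t\theta$, a bar
denotes the mean over $\theta\in\Sp$, and \eqref{eq:main} reads
\begin{equation}\label{eq:cyl}
  u_{tt}+8u_t+\Delta_\theta u+e^{2t}f(u)=0.
\end{equation}

\subsection{Local estimates and $\varepsilon$-regularity}

Let $(u)_{x,r}$ be the mean of $u$ over $B_r(x)$, and put
\[
  E_u(x,r)=\fint_{B_r(x)}|u-(u)_{x,r}|.
\]
We omit $u$ when it is understood, and $x$ when $x=0$.

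We use one external estimate, \cite[Theorem~1.2]{CFRS}: if $u\in C^2(B_1)$ is
stable and $f\ge0$ is locally Lipschitz, then
$\|\nabla u\|_{L^2(B_{1/2})}\le C\|u\|_{L^1(B_1)}$. Rescaling it, and testing
\eqref{eq:main} with a cutoff, we obtain for classical stable solutions
\begin{equation}\label{eq:cacc}
  r^{-8}\!\int_{B_{r/2}(x)}|\nabla u|^2\le CE(x,r)^2,\qquad
  r^{-8}\!\int_{B_{r/2}(x)}f(u)\le CE(x,r).
\end{equation}

\begin{lemma}\label{lem:tail}
Let $v\in H^1(B_2)$ satisfy $-\Delta v=g$ with $0\le g\in L^1_{\rm loc}(B_2)$.
Then
\[
  \int_{B_1\cap\{v>2M\}}g\le CM^{-1}\|v\|_{H^1(B_2)}^2
  \qquad\text{for every }M>0.
\]
\end{lemma}

\begin{proof}
Test with $\eta\min\{(v-M)_+/M,1\}$, where $\eta$ is a cutoff equal to one on
$B_1$. The left side is at most
\[
  M^{-1}\|\nabla v\|_{L^2}^2+C\|\nabla v\|_{L^2}\,|\{v>M\}|^{1/2}.
\]
Chebyshev's inequality completes the proof.
\end{proof}

The next lemma is an elementary relative of the $\varepsilon$-regularity theorem
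of \cite{FF}.

\begin{lemma}\label{lem:eps}
There is $\varepsilon_0>0$ with the following property. If $u$ is a classical
stable solution in $B_1$ with $(u)_{0,1}=0$, $E(1)\le\varepsilon_0$ and
$f(1)\le\varepsilon_0$, then $|u|\le1$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Fix $x\in B_{1/2}$ and $\tau\in(0,1/8)$. Put $r_j=\tau^j/2$, $E_j=E(x,r_j)$ and
$a_j=(u)_{x,r_j}$. Then $E_0+|a_0|\le C\varepsilon_0$.

Suppose $a_j\le1/2$. Apply Lemma~\ref{lem:tail} with $M=1/4$ to
$u(x+r_j\,\cdot/4)-a_j$, whose $H^1(B_2)$ norm is at most $CE_j$ by
\eqref{eq:cacc}. Since $f(u)\le\varepsilon_0$ where $u\le1$, we get
\[
  m_j:=r_j^{-8}\int_{B_{r_j/4}(x)}f(u)\le C(E_j^2+\varepsilon_0r_j^2).
\]
In $B_{r_j/4}(x)$, the function $u$ is the sum of a harmonic function and the
Newtonian potential of $f(u)\mathbf 1_{B_{r_j/4}(x)}$. This potential has mean at
most $Cm_j$ over $B_{r_j}(x)$. Hence
\[
  E_{j+1}\le C\tau E_j+C\tau^{-10}m_j,\qquad
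  |a_{j+1}-a_j|\le C\tau^{-10}E_j.
\]
Fix $\tau$ with $C\tau\le1/4$. If $\varepsilon_0$ is small, induction gives
$E_j\le C\varepsilon_02^{-j}$ and $|a_j|\le C\varepsilon_0\le1/2$ for all $j$.
Finally, $a_j\to u(x)$.
\end{proof}

\subsection{The dilation field and the wave operator}

For a classical stable solution $u$, define
\[
  q(h)=\int_{\R\times\Sp}\Bigl(h_t^2+|\nabla_\theta h|^2
       +\bigl(16-e^{2t}f'(u)\bigr)h^2\Bigr),\qquad
  H(t)=\int_{\Sp}\bigl(3u_t^2+|\nabla_\theta u|^2\bigr).
\]
The quantity $q(h)$ is the left side of \eqref{eq:stable} for $\phi=e^{-4t}h$.
Thus $q$ is nonnegative on compactly supported Lipschitz functions. We write
$q(\cdot,\cdot)$ for the associated bilinear form.

Inequality \eqref{eq:defect} below is a cylindrical form of
\cite[Lemma~2.1]{CFRS}, and \eqref{eq:mono} is the estimate behind the $BMO$
bound of \cite{PZZ}.

\begin{lemma}\label{lem:dilation}
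Let $u$ be a classical stable solution near $\overline{B_R}$. For smooth $h$ and
Lipschitz $\zeta=\zeta(t)$, both compactly supported in $\{t\le\log R\}$,
\begin{gather}
  q(u_t,h)=2\int u\,(3h_{tt}-\Delta_\theta h),\label{eq:wave}\\
  0\le q(\zeta u_t)\le\int\Bigl(\tfrac13\zeta'^2-(\zeta^2)'\Bigr)H\dd t.
  \label{eq:defect}
\end{gather}
Moreover,
\begin{equation}\label{eq:mono}
  r^{-8}\!\int_{B_r}|\nabla u|^2\le CR^{-8}\!\int_{B_R\setminus B_{R/2}}|\nabla u|^2
  \quad(r\le R/2),\qquad E(r)\le CE(R)\quad(r\le R).
\end{equation}
\end{lemma}

\begin{proof}
Since $f\in C^1$, we have $u\in W^{3,p}_{\rm loc}$ for all $p<\infty$.
Differentiate \eqref{eq:cyl} in $t$, and use \eqref{eq:cyl} again to eliminate
the term $2e^{2t}f(u)$. The result is
\[
  \bigl(-\partial_t^2-\Delta_\theta+16-e^{2t}f'(u)\bigr)u_t
  =2(3u_{tt}-\Delta_\theta u).
\]
This proves \eqref{eq:wave}. Multiplying the same identity by $\zeta^2u_t$ gives
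\[
  q(\zeta u_t)=\int\zeta'^2u_t^2-\int(\zeta^2)'H\dd t,
\]
and \eqref{eq:defect} follows.

As $H=O(e^{2t})$ at $-\infty$, we may take $\zeta=\min\{e^t/r,1\}$ for
$e^t\le R/2$, with $\zeta$ decreasing linearly to zero at $t=\log R$. For
$e^t<r$, the bracket in \eqref{eq:defect} is at most $-e^{2t}/r^2$. Therefore
\[
  \int_{-\infty}^{\log r}r^{-2}e^{2t}H\dd t\le C\int_{\log(R/2)}^{\log R}H\dd t,
\]
which implies the first part of \eqref{eq:mono}. The second part is trivial for
$r\ge R/4$. For $r<R/4$ it follows from Poincar\'e's inequality, the first part
applied in $B_{R/2}$, and \eqref{eq:cacc}.
\end{proof}

\subsection{Classification of pinned limits}

In the next statement $f$ need not be differentiable, and stability is not
assumed.

\begin{proposition}\label{prop:rigid}
Let $f:\R\to[0,\infty)$ be convex and nondecreasing. Let
$v\in H^1_{\rm loc}(\R^{10})$ solve $-\Delta v=f(v)\in L^1_{\rm loc}$. Suppose that
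\[
  \sup_{r>0}r^{-8}\!\int_{B_r}|\nabla v|^2<\infty,\qquad
  \bar v(t)=-2t,\qquad
  3v_{tt}=\Delta_\theta v\ \text{ in distributions on }\R\times\Sp.
\]
Then $v=-2\log|x|$ and $f(s)=16e^s$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $v$. Put $V=v+2t$. Then $\bar V=0$, so $V$
is bounded in $H^1([t,t+1]\times\Sp)$ uniformly in $t$.

\step{Step 1: Exponential bounds for $f$.}
Averaging \eqref{eq:cyl} gives $\overline{f(v)}=16e^{-2t}$. By Jensen's
inequality, $f(s)\le16e^s$.

The functions $v^\tau(x)=v(e^\tau x)+2\tau$, $\tau\in\R$, are bounded in
$H^1(B_2)$. They solve \eqref{eq:main} with $f^\tau(s)=e^{2\tau}f(s-2\tau)$, and
$\int_{B_1}f^\tau(v^\tau)=2|\Sp|$. By Lemma~\ref{lem:tail}, for a fixed large
$M$ at least half of this integral comes from $\{v^\tau\le2M\}$. Thus
$f^\tau(2M)\ge c$ for all $\tau$. Using convexity for the derivative, we obtain
\begin{equation}\label{eq:expbounds}
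  ce^s\le f(s)\le16e^s,\qquad 0\le f'(s)\le Ce^s\ \text{ a.e.}
\end{equation}

\step{Step 2: An equation on each ray.}
Substituting the wave equation into \eqref{eq:cyl} yields
\begin{equation}\label{eq:ray}
  4v_{tt}+8v_t+e^{2t}f(v)=0.
\end{equation}
Hence, for almost every $\theta$, the function $e^{2t}v_t$ is locally absolutely
continuous and nonincreasing in $t$. For almost every $\theta$ it also belongs to
$L^2(-\infty,0)$, so it tends to zero at $-\infty$. Thus $v_t<0$, and since $f$
is nondecreasing,
\begin{equation}\label{eq:slope}
  -v_t=\tfrac14e^{-2t}\int_{-\infty}^te^{4s}f(v(s,\theta))\dd s
  \ge\tfrac1{16}e^{2t}f(v)\ge ce^{2t+v}.
\end{equation}
Integrating $(e^{-v})_t\ge ce^{2t}$ gives $V\le C$. By \eqref{eq:expbounds},
$e^{2t}f(v)$ is therefore bounded.

Elliptic estimates for \eqref{eq:cyl} now bound $V$ in $C^{1,1/2}$, uniformly on
the cylinder. Then $e^{2t}f(v)$ is uniformly Lipschitz, and $V$ is bounded in
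$C^{2,1/2}$. In particular \eqref{eq:ray} holds on every ray, and
$c\le-v_t\le C$ by \eqref{eq:slope}.

\step{Step 3: A ray on which the angular gradient vanishes.}
Fix $\theta_0\in\Sp$. Since $v(\cdot,\theta_0)$ is strictly monotone, $f$ is
differentiable at $v(t,\theta_0)$ for all but countably many $t$. Set
\[
  p(t)=e^{2t}f'(v(t,\theta_0)),\qquad
  \mathcal L=4\partial_t^2+8\partial_t+p.
\]
By \eqref{eq:ray}, the difference $D=v(\cdot,\theta)-v(\cdot,\theta_0)$ solves
\begin{equation}\label{eq:diff}
  4D''+8D'+p_\theta D=0.
\end{equation}
Here $p_\theta$ is uniformly bounded, and $p_\theta\to p$ almost everywhere as
$\theta\to\theta_0$. Dividing by the distance from $\theta$ to $\theta_0$ shows
that $\mathcal L(\partial_ev)=0$ for every vector $e$ tangent to $\Sp$ at
$\theta_0$.

The Wronskian of two such solutions is a multiple of $e^{-2t}$. It is bounded on
$\R$ by Step~2, so it vanishes. Consequently the $C^1$ map
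\[
  \Theta:\Sp\to\R^2,\qquad\Theta(\theta)=\bigl(v(0,\theta),v_t(0,\theta)\bigr),
\]
has rank at most one everywhere.

Suppose the rank were equal to one everywhere. As $\Sp$ is simply connected, we
could choose a continuous unit vector $T(\theta)$ spanning the image of
$\mathrm d\Theta$. By the rank theorem, $\Theta$ is locally a submersion onto an
arc. The nowhere vanishing form $T\cdot\mathrm d\Theta$ is then locally the
differential of the arclength parameter. It is therefore the differential of a
function on $\Sp$. This is impossible at a maximum point of that function.

Thus $\mathrm d\Theta(\theta_0)=0$ for some $\theta_0$, which we now fix.
Uniqueness for $\mathcal L$ gives $\nabla_\theta v(t,\theta_0)=0$ for all $t$.
Divide \eqref{eq:diff} by the squared distance, and let $\theta\to\theta_0$ along
a geodesic. This shows that $\nabla^2_\theta v(e,e)$ is annihilated by
$\mathcal L$ along the ray. Taking the trace and using the wave equation, we
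conclude that
\begin{equation}\label{eq:Lw}
  \mathcal L(w')=0,\qquad\text{where }w=v_t(\cdot,\theta_0).
\end{equation}

\step{Step 4: Identification of $f$ and $v$.}
Differentiating \eqref{eq:ray} along this ray gives $4w''=(16-p)w$. Thus $w''$ is
bounded, and so is $w'''$ by \eqref{eq:Lw}. Substitute $p=16-4w''/w$ into
\eqref{eq:Lw} and divide by $4w$:
\[
  \Bigl(\frac{w''}w\Bigr)'+2\frac{w''}w+4\frac{w'}w=0.
\]
With $k=w'/w$ we have $w''/w=k'+k^2$. The bounded function
\[
  \Lambda=k'+k^2+2k+4\log|w|
\]
therefore satisfies $\Lambda'=-2k^2$. Hence $k\in L^2(\R)$. Since $k'$ and $k''$
are bounded, both $k$ and $k'$ tend to zero at $\pm\infty$. So $w$ has limits at
$\pm\infty$, and both equal $-2$ because $V$ is bounded. It follows that
$\Lambda(-\infty)=\Lambda(+\infty)$, and $k\equiv0$.

Thus $v(t,\theta_0)=-2t+c_1$ for a constant $c_1$, and \eqref{eq:ray} gives
$f(s)=16e^{s-c_1}$. On any ray, $Y=V-c_1$ is now a solution of
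\[
  Y''+2Y'+4(e^Y-1)=0
\]
with bounded derivatives. The bounded nonnegative energy
$\frac12Y'^2+4(e^Y-1-Y)$ has derivative $-2Y'^2$. As before, $Y'$ and $Y''$ tend
to zero at $-\infty$. The equation then gives $Y\to0$ there, so the energy
vanishes identically. Hence $V\equiv c_1$, and $c_1=\bar V=0$.
\end{proof}

\begin{proposition}\label{prop:pinning}
Let $u_k$ be classical stable solutions near $\overline{B_1}$. Suppose that
\[
  E_{u_k}(\vartheta_k)\ge\tfrac12E_{u_k}(1)>0,\qquad\vartheta_k\to0.
\]
After passing to a subsequence, there are $r_k\to0$ with $r_k>\vartheta_k$, and
numbers $A_k>0$ and $b_k$, such that
\[
  v_k:=A_k^{-1}\bigl(u_k(r_k\,\cdot)-b_k\bigr)\longrightarrow-2\log|x|
  \qquad\text{in }C^1_{\rm loc}(\R^{10}\setminus\{0\}).
\]
The nonlinearities of $v_k$ converge locally uniformly to $16e^s$.
\end{proposition}

\begin{proof}
Normalize $E_{u_k}(1)=1$ and put $L=L_k=-\log\vartheta_k$. By \eqref{eq:mono} and
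\eqref{eq:cacc},
\begin{equation}\label{eq:pinned}
  c\le E_{u_k}(r)\le C\quad(\vartheta_k\le r\le1),\qquad
  \int_t^{t+1}H\le C\quad(t\le-2).
\end{equation}

\step{Step 1: A range of scales with small defect.}
Fix a Lipschitz function $\chi$, supported in $[-2,2]$ and equal to one on
$[-1,1]$. Put $\zeta_s(t)=\chi((t-s)/\sqrt L)$ for
$s\in[s_1,s_2]=[-2L/3,-L/3]$. We have
\[
  \int\zeta_s'^2H\dd t\le CL^{-1/2},\qquad
  \int_{s_1}^{s_2}(\zeta_s^2)'\dd s=\zeta_{s_1}^2-\zeta_{s_2}^2,\qquad
  \int\zeta_s^2H\dd t\le CL^{1/2}.
\]
Averaging \eqref{eq:defect} over $s$ therefore gives an $s\in[s_1,s_2]$ with
\begin{equation}\label{eq:small}
  q(\zeta_s\,\partial_tu_k)\le CL^{-1/2}.
\end{equation}
Let $r_k=e^s$ and $v_k=u_k(r_k\,\cdot)-(u_k)_{0,r_k}$. Along a subsequence,
$v_k\to v$ weakly in $H^1_{\rm loc}(\R^{10})$, strongly in $L^1_{\rm loc}$, and
almost everywhere. For all $r>0$ the limit satisfies $c\le E_v(r)\le C$ and
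$r^{-8}\int_{B_r}|\nabla v|^2\le C$.

\step{Step 2: The wave equation and normalization.}
Let $q_k$ be the form associated with $v_k$, and fix
$h\in C_c^\infty(\R\times\Sp)$. Since the nonlinearities are nondecreasing,
$q_k(h)$ is bounded above independently of $k$. For large $k$, the translated
cutoff in \eqref{eq:small} equals one near the support of $h$. The
Cauchy--Schwarz inequality for the nonnegative form $q_k$ then gives
$q_k(\partial_tv_k,h)\to0$. By \eqref{eq:wave}, $3v_{tt}=\Delta_\theta v$.

In particular $\bar v=-2At+b$ for constants $A,b$. The nonnegative measure
$-e^{2t}\Delta v$ has spherical mean $16A$, so $A\ge0$. If $A=0$, then $v$ is
harmonic off the origin, and hence in $\R^{10}$ because $v\in H^1_{\rm loc}$. The
upper bound on $E_v$ makes $v$ constant, which contradicts the lower bound. So
$A>0$. Replacing $v_k$ by $(v_k-b)/A$, we may assume $\bar v=-2t$.

\step{Step 3: The limiting equation.}
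Let $f_k$ be the nonlinearity of $v_k$. The function $v$ is not bounded above in
$B_1$, while $\int_{B_1}f_k(v_k)$ is bounded by \eqref{eq:cacc}. As $f_k$ is
nondecreasing, $f_k(M)$ is bounded for each $M$. By convexity, a subsequence of
$f_k$ converges locally uniformly to a convex nondecreasing $f\ge0$.

Lemma~\ref{lem:tail} shows that $f_k(v_k)$ is locally equi-integrable. Therefore
$-\Delta v=f(v)$. By Proposition~\ref{prop:rigid}, $v=-2\log|x|$ and
$f(s)=16e^s$.

Finally, fix $x\ne0$. If $r$ is small and $k$ is large, Lemma~\ref{lem:eps}
applies to $v_k(x+r\,\cdot)-(v_k)_{x,r}$. Thus $v_k$ and $\Delta v_k$ are
uniformly bounded near $x$, and the convergence is in $C^1$ there.
\end{proof}

\section{\bf Persistence of radial symmetry at a fixed center}\label{sec:persistence}

Let $u$ be a classical stable solution near $\overline{B_r(y)}$. Define its
\emph{asymmetry} by
\[
  \As(u;y,r)=\sup_{0<|x-y|\le r}
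  \frac{\bigl|\nabla u(x)-U_y'(|x-y|)\frac{x-y}{|x-y|}\bigr|}{|U_y'(|x-y|)|}.
\]
We set $\As=\infty$ if $U_y'$ vanishes somewhere in $(0,r]$. If $\As<1$, then $y$
is the only critical point of $u$ in $B_r(y)$.

\subsection{An a priori estimate for the asymmetry}

\begin{lemma}\label{lem:apriori}
There is $\delta_0\in(0,1/2)$ with the following property. Let $u$ be a classical
stable solution in $B_{3/2}$ with $\delta:=\As(u;0,1)\le\delta_0$. Let $\beta$ be
the same supremum, restricted to $1/4\le|x|\le1$. Then $\delta\le C\beta$.
\end{lemma}

\begin{proof}
We may assume $\delta>0$. Put
\[
  U(t)=\bar u,\qquad\psi=-U_t,\qquad z=u-U,\qquad g(t)=\overline{f(u)}.
\]
Unless stated otherwise, $t\le0$. By hypothesis,
\begin{equation}\label{eq:z}
  \psi>0,\qquad z_t^2+|\nabla_\theta z|^2\le\delta^2\psi^2,\qquad
  |z|\le\operatorname{osc}_{\Sp}z\le\pi\delta\psi.
\end{equation}

\step{Step 1: The translation and dilation fields.}
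Averaging \eqref{eq:cyl} gives
\[
  \psi_t+8\psi=e^{2t}g,\qquad
  \psi(t)=e^{2t}\int_{-\infty}^te^{10(s-t)}g(s)\dd s.
\]
Since $u_t<0$, the function $g$ is nonincreasing. Hence
\begin{equation}\label{eq:G}
  G:=20-\frac{2e^{2t}g}\psi
  =\frac{20e^{2t}}\psi\int_{-\infty}^te^{10(s-t)}\bigl(g(s)-g(t)\bigr)\dd s
  \in[0,20].
\end{equation}
It follows that $-8\psi\le\psi_t\le2\psi$. The lower bound also holds for small
$t>0$. In particular, values of $\psi$ at bounded distance in $t$ are comparable.
Since $e^t|\nabla u|$ is comparable to $\psi$, estimate \eqref{eq:mono} gives
\begin{equation}\label{eq:psi}
  \psi(s)\le C\psi(t)\qquad(s\le t\le0).
\end{equation}

Set $W=-e^{2t}g_t/\psi$ and $\chi=e^{-t}\psi$. Differentiating the equation for
$\psi$, we find
\begin{equation}\label{eq:fields}
  \psi_{tt}+8\psi_t+(W-20)\psi=-G\psi,\qquad
  \chi_{tt}+8\chi_t+(W-9)\chi=0.
\end{equation}
Recall that $9$ and $20$ are the first two positive eigenvalues of
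$-\Delta_\theta$ on $\Sp$.

\step{Step 2: The nonlinear error is controlled by $G$.}
The function $\gamma(t)=f'(U(t))$ is nonincreasing, because $f$ is convex. Put
$\kappa=2\pi\delta$. If $\delta_0$ is small, then \eqref{eq:z} and the bounds on
$\psi_t$ give
\[
  U(t+\kappa)\le u(t,\cdot)\le U(t-\kappa).
\]
So $f'$ takes values in $[\gamma(t+\kappa),\gamma(t-\kappa)]$ on the range of
$u(t,\cdot)$. The number $e^{-2t}W$ lies in the same interval, since it is the
average of $f'(u)$ with the positive weight $-u_t/\psi$, whose mean is one.

Subtract from \eqref{eq:cyl} its mean. Then apply the mean value theorem to
$f(u(t,\theta))-f(u(t,\theta'))$ and average over $\theta'$. We obtain
\begin{equation}\label{eq:zeq}
  z_{tt}+8z_t+\Delta_\theta z+Wz=-\mathcal R,\qquad
  |\mathcal R|\le\pi\delta\psi\,\omega,
\end{equation}
where $\omega(t)=e^{2t}\bigl(\gamma(t-\kappa)-\gamma(t+\kappa)\bigr)$.

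Let $I_t=[t-1,t+1]\cap(-\infty,0]$. For $a<b$ we have
\[
  \int_a^b\bigl(\gamma(s-\kappa)-\gamma(s+\kappa)\bigr)\dd s\le2\kappa\,\gamma(a-\kappa),
\]
and so $\int_{I_t}\omega\le C\delta e^{2t}\gamma(t-2)$. On the other hand,
$-g'(s)\ge\gamma(t-2)\psi(s)$ for $s\in[t-4,t-3]$. Thus
$g(t-4)-g(t)\ge c\gamma(t-2)\psi(t)$, and \eqref{eq:G} gives
$G(t)\ge ce^{2t}\gamma(t-2)$. Together these bounds yield
\begin{equation}\label{eq:key}
  \int_{I_t}\omega\le C\delta\,G(t)\le C\delta,\qquad e^{2t}\gamma(t-2)\le C.
\end{equation}

\step{Step 3: Spherical harmonics of degree one.}
Write $z=z_1+z_2$, where $z_1$ is the projection onto the spherical harmonics of
degree one. Decompose $\mathcal R=\mathcal R_1+\mathcal R_2$ in the same way, and
let $\|\cdot\|$ denote the norm of $L^2(\Sp)$.

By \eqref{eq:fields} and \eqref{eq:zeq}, the quotient $\xi=z_1/\chi$ satisfies
\[
  (e^{6t}\psi^2\xi_t)_t=-e^{7t}\psi\,\mathcal R_1.
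\]
By \eqref{eq:z}, $\|\xi\|+\|\xi_t\|\le C\delta e^t$, so there are no boundary
terms at $-\infty$. Using \eqref{eq:psi} and \eqref{eq:key}, we get
\[
  e^{6t}\psi^2\|\xi_t\|\le C\delta\int_{-\infty}^te^{7s}\psi^2\omega\dd s
  \le C\delta^2e^{7t}\psi(t)^2.
\]
A second integration gives $\|\xi\|\le C\delta^2e^t$, that is,
\begin{equation}\label{eq:mode1}
  \|z_1\|\le C\delta^2\psi.
\end{equation}

\step{Step 4: Reduction to the higher harmonics.}
Put $Y=\|z_2\|/\psi$ and $M=\sup_{t\le0}Y$. By \eqref{eq:z}, we have
$Y\le C\delta$ and $Y(0)\le C\beta$, and $Y$ is $C\delta$-Lipschitz.

The last bound in \eqref{eq:key} gives
\[
  |z_{tt}+8z_t+\Delta_\theta z|=e^{2t}|f(u)-g|\le C(|z|+\|z\|).
\]
Interior $W^{2,p}$ estimates, iterated in $p$, show that for $t\le-1$,
\[
  \sup_{\Sp}\bigl(|z_t|+|\nabla_\theta z|\bigr)(t,\cdot)
  \le C\sup_{s\in I_t}\|z(s,\cdot)\|.
\]
With \eqref{eq:mode1}, this yields $\delta\le\beta+C(M+\delta^2)$. If
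$\delta\le4\beta$ we are done. Otherwise, for small $\delta_0$,
\begin{equation}\label{eq:M}
  M\ge c\delta.
\end{equation}

\step{Step 5: A maximum principle for $Y$.}
Put $\mu=e^{8t}\psi^2$ and $Z=z_2/\psi$. By \eqref{eq:fields} and \eqref{eq:zeq},
\[
  (\mu Z_t)_t=\mu\bigl((-\Delta_\theta-20+G)Z-\mathcal R_2/\psi\bigr).
\]
The function $Z$ contains only harmonics of degree at least two. Taking the inner
product with $Z/Y$, we deduce
\begin{equation}\label{eq:Y}
  (\mu Y_t)_t\ge\mu(GY-C\delta\omega)\qquad\text{on }\{Y>0\}.
\end{equation}

Choose $t_0<0$ with $Y(t_0)>3M/4$. Let $(a,b)$ be the component of
$\{t<0:Y>M/2\}$ that contains $t_0$, where possibly $a=-\infty$. The Lipschitz
bound and \eqref{eq:M} give $t_0-a\ge c$.

Fix $t\in[t_0,b)$. Each point of $(a,t)$ belongs to $I_s$ for a set of
$s\in(a,t)$ of measure at least $c$, and $\mu$ is comparable to $\mu(s)$ on
$I_s$. By Fubini's theorem and \eqref{eq:key},
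\[
  \int_a^t\mu\omega\le C\int_a^t\mu(s)\Bigl(\int_{I_s}\omega\Bigr)\dd s
  \le C\delta\int_a^t\mu G.
\]
If $a$ is finite, then $Y_t(a)\ge0$. If $a=-\infty$, then $\mu Y_t\to0$ there. In
either case, integrating \eqref{eq:Y} gives
\[
  \mu Y_t(t)\ge\bigl(\tfrac12M-C\delta^2\bigr)\int_a^t\mu G\ge0,
\]
by \eqref{eq:M}, provided $\delta_0$ is small. Thus $Y$ is nondecreasing on
$[t_0,b)$, which forces $b=0$. We conclude that
$c\delta\le M\le\frac43Y(0)\le C\beta$.
\end{proof}

\subsection{Continuity in the boundary data}

Lemma~\ref{lem:apriori} assumes small asymmetry at every scale. We remove this
assumption by deforming the solution to a radial one.

\begin{proposition}\label{prop:continuity}
Let $v_k$ be classical stable solutions in $B_4$. Suppose that their
nonlinearities $f_k$ converge locally uniformly to $16e^s$, and that
$v_k\to-2\log|x|$ in $C^1_{\rm loc}(B_4\setminus\{0\})$. Then there are points
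$y_k\to0$ with $\As(v_k;y_k,1)\to0$.
\end{proposition}

\begin{proof}
Here $o(1)$ denotes a quantity that tends to zero as $k\to\infty$, uniformly in
the parameter $\sigma$ introduced below.

\step{Step 1: A path of stable solutions.}
By stability in $B_4$, the operator $-\Delta-f_k'(v_k)$ has positive first
Dirichlet eigenvalue in $B_3$. So it satisfies the maximum principle in $B_3$ and
in $B_2$, as does any operator with a smaller potential.

For $\sigma\in[0,1]$, consider the problem
\[
  -\Delta u^\sigma=f_k(u^\sigma)\ \text{ in }B_2,\qquad
  u^\sigma=(1-\sigma)v_k+\sigma\min_{\partial B_2}v_k\ \text{ on }\partial B_2.
\]
Monotone iteration from the harmonic extension of the data gives a solution
$u^\sigma\le v_k$. Since $f_k'$ is nondecreasing, $u^\sigma$ is stable, and it is
the only solution below $v_k$. Uniqueness and Schauder estimates show that
$\sigma\mapsto u^\sigma$ is continuous in $C^2_{\rm loc}(B_2)$.

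We have $u^0=v_k$, and $u^1$ is radial by construction. Also
$f_k(u^\sigma)\ge f_k(-2)>0$ for large $k$. Hence the spherical means of
$u^\sigma$ about any point have negative derivative.

\step{Step 2: The path stays close to the logarithm.}
Let $h>0$ solve $-\Delta h=f_k'(v_k)h$ in $B_3$, with $h=1$ on $\partial B_3$. By
convexity, $d=v_k-u^\sigma\ge0$ satisfies $-\Delta d\le f_k'(v_k)d$. Moreover
$d=o(1)$ on $\partial B_2$. The maximum principle gives
\[
  0\le d\le o(1)\,h\big/\min_{\partial B_2}h\qquad\text{in }B_2.
\]
The potentials $f_k'(v_k)\le f_k(v_k+1)$ are locally uniformly bounded off the
origin. By Harnack's inequality, $d=o(1)$ locally uniformly in
$B_2\setminus\{0\}$. Elliptic estimates then give $u^\sigma\to-2\log|x|$ in
$C^1_{\rm loc}(B_2\setminus\{0\})$, uniformly in $\sigma$.

Consequently, any critical point $y\in\overline{B_{1/2}}$ of $u^\sigma$ satisfies
$|y|=o(1)$. The quantity $\beta$ of Lemma~\ref{lem:apriori}, computed about $y$,
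is then also $o(1)$. Thus, for $y\in\overline{B_{1/2}}$,
\begin{equation}\label{eq:improve}
  \As(u^\sigma;y,1)\le\delta_0\quad\Longrightarrow\quad
  |y|+\As(u^\sigma;y,1)=o(1).
\end{equation}

\step{Step 3: The continuity argument.}
Fix a large $k$. Let $\mathcal T$ be the set of $\sigma$ for which
$\As(u^\sigma;y,1)\le\delta_0$ for some $y\in\overline{B_{1/2}}$. This set is
closed and contains $1$.

Let $\sigma\in\mathcal T$. By \eqref{eq:improve}, we have $|y|<1/2$ and
$\As(u^\sigma;y,1)<\delta_0$. Let $x\to y$ in the definition of $\As$. This shows
that $D^2u^\sigma(y)$ differs from $-\frac1{10}f_k(u^\sigma(y))I$ by a relative
error at most $\delta_0$ in operator norm. So $y$ is a nondegenerate critical
point. For $\sigma'$ near $\sigma$, the solution $u^{\sigma'}$ has a critical
point $y'$, with $y'\to y$ as $\sigma'\to\sigma$.

The identity
\[
  r^{-1}\nabla u^{\sigma'}(y'+r\theta)
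  =\int_0^1D^2u^{\sigma'}(y'+\tau r\theta)\,\theta\dd\tau
\]
shows that the left side converges uniformly on $(0,1]\times\Sp$ as
$\sigma'\to\sigma$. The same is then true of $U_{y'}'(r)/r$, whose limit is
bounded away from zero. Hence $\As(u^{\sigma'};y',1)\to\As(u^\sigma;y,1)$, and
$\mathcal T$ is open.

Therefore $0\in\mathcal T$, and \eqref{eq:improve} completes the proof.
\end{proof}

\section{\bf Isolated singularities and entire solutions}\label{sec:proofs}

The two preceding sections combine into an estimate that is uniform in $f$.

\begin{proposition}\label{prop:uniform}
For every $\delta\in(0,1/2]$ there is $\vartheta\in(0,1/4)$ with the following
property. Let $u$ be a classical stable solution near $\overline{B_1}$ with
$E(\vartheta)\ge\frac12E(1)>0$. Then there are $r\in(\vartheta,1/4)$ and
$y\in B_{r/2}$ such that
\[
  \As(u;y,r)\le\delta,\qquad
  |\nabla u(x)|\le\frac{CE(1)}{|x-y|}\quad\text{in }B_r(y).
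\]
\end{proposition}

\begin{proof}
If the first conclusion failed for every $\vartheta$, there would be
counterexamples $u_k$ with $\vartheta_k\to0$. Propositions~\ref{prop:pinning}
and~\ref{prop:continuity} would give $\As(u_k;r_ky_k,r_k)\to0$ with $y_k\to0$
along a subsequence. This is a contradiction.

For $s\le r$, the divergence theorem, \eqref{eq:cacc} and \eqref{eq:mono} give
\[
  s|U_y'(s)|=Cs^{-8}\int_{B_s(y)}f(u)\le CE(y,2s)\le CE(y,1/2)\le CE(1).
\]
The gradient bound follows from this and the first conclusion.
\end{proof}

\subsection{The singular set}

\begin{proof}[Proof of Theorem~\ref{thm:isolated}]
Fix $x_0\in\Omega$ and write $E(r)=E_u(x_0,r)$. The inequality $E(r)\le CE(R)$
for $r\le R$ passes to the limit from \eqref{eq:mono}. We distinguish two cases.

\step{Case 1: For some $\vartheta\in(0,1)$, we have $E(\vartheta R)\le E(R)/2$
for all small $R$.}
Then $E(r)$ decays like a positive power of $r$, and $(u)_{x_0,r}$ converges to a
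finite number $a$.

Suppose $f_k(a+2)$ is bounded along a subsequence. For small $r$ and large $k$ in
that subsequence, Lemma~\ref{lem:eps} applies to
$u_k(x_0+r\,\cdot)-(u_k)_{x_0,r}$. Hence $u$ is bounded near $x_0$.

Suppose instead that $f_k(a+2)\to\infty$. As $f_k(u_k)$ is bounded in
$L^1_{\rm loc}$ and $f_k$ is nondecreasing, $u\le a+2$ almost everywhere. Being
superharmonic, $u$ is also locally bounded below.

In both situations a neighborhood of $x_0$ is disjoint from $\Sigma(u)$.

\step{Case 2: The condition of Case 1 fails.}
Given $\delta\in(0,1/2]$, take $\vartheta$ from Proposition~\ref{prop:uniform}.
There is a small $R$ with $E(\vartheta R)>E(R)/2$, and necessarily $E(R)>0$. The
same inequalities hold for $u_k$ when $k$ is large.

Proposition~\ref{prop:uniform} gives $r_k\in(\vartheta R,R/4)$ and
$y_k\in B_{r_k/2}(x_0)$ such that
\[
  \As(u_k;y_k,r_k)\le\delta,\qquad
  |\nabla u_k(x)|\le\frac{K}{|x-y_k|}\quad\text{in }B_{r_k}(y_k),
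\]
with $K$ independent of $k$. Along a subsequence, $r_k\to r>0$ and $y_k\to y$,
with $|y-x_0|\le r/2$. In $B_r(y)$ we then have $|\nabla u|\le K/|x-y|$. So this
neighborhood of $x_0$ contains no singular point other than possibly $y$. This
proves (i).

If $x_0\in\Sigma(u)$, then Case 2 holds and $y=x_0$. Let $u_k^\sharp$ be the
spherical average of $u_k$ about $y_k$, regarded as a function of $x$. The bound
on the asymmetry reads
\[
  |\nabla(u_k-u_k^\sharp)|\le-\delta\,\frac{x-y_k}{|x-y_k|}\cdot\nabla u_k^\sharp.
\]
The left side is convex in the gradients and the right side is linear. The
inequality therefore passes to the weak limit in $B_r(y)\setminus\{y\}$, which
proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:extremal}]
Theorem~\ref{thm:isolated} applies directly to $u^*=\lim u_\lambda$. If $\Omega$
is convex, the method of moving planes bounds $u_\lambda$ by
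$C_\Omega\|u_\lambda\|_{L^1(\Omega)}$ in a fixed neighborhood of $\partial\Omega$;
see \cite{dFLN} and the proof of \cite[Corollary~1.4]{CFRS}. Then $\Sigma(u^*)$
is compact and discrete, hence finite.

Weak stable solutions are local limits of classical ones by
\cite[Proposition~4.2]{CFRS}. We recall the argument to check that the
approximating nonlinearities belong to $\Cl$.

Fix a ball $B\Subset\Omega$. Let $f_k\in\Cl$ agree with $f$ on $(-\infty,k]$ and
be affine on $[k,\infty)$. Monotone iteration from the harmonic extension of $u$
gives solutions $u_k\in u+H^1_0(B)$ of $-\Delta u_k=f_k(u_k)$, with
$u_k\le u_{k+1}\le u$. They are classical in $B$ because $f_k$ is Lipschitz. They
are stable because $f_k'(u_k)\le f'(u)$.

From $-\Delta(u-u_k)\le-\Delta u$ we get
$\|\nabla(u-u_k)\|_{L^2(B)}\le\|\nabla u\|_{L^2(B)}$. The limit
$d=\lim(u-u_k)\ge0$ therefore belongs to $H^1_0(B)$, and
\[
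  -\Delta d=f(u)-f(u-d)\le f'(u)d\qquad\text{in }B.
\]
Testing with $d$ shows that $d$, extended by zero, minimizes the nonnegative form
in \eqref{eq:stable}. Thus $-\Delta d=f'(u)d\ge0$ in $\Omega$. Since $d$ vanishes
outside $B$, the strong minimum principle gives $d\equiv0$.
\end{proof}

\subsection{Entire solutions}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
We may assume that $u$ is not constant, so that $E(R)>0$ for large $R$. For every
$\vartheta\in(0,1)$ there are arbitrarily large $R$ with
$E(\vartheta R)\ge E(R)/2$. Otherwise $E(R)\ge cR^\alpha$ for some $c,\alpha>0$
and all large $R$, contrary to \eqref{eq:growth}.

Proposition~\ref{prop:uniform} therefore gives radii $r_j\to\infty$ and points
$y_j\in B_{r_j/2}$ with $\As(u;y_j,r_j)\le1/(j+1)$. The balls $B_{r_j}(y_j)$
exhaust $\R^{10}$, and $y_j$ is the only critical point of $u$ in the $j$-th
ball. Hence $y_j=y_1$ for large $j$. Letting $j\to\infty$ shows that $u$ is
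radial about $y_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
Inserting a cutoff in \eqref{eq:stable} gives $\int_{B_R}e^u\le CR^8$. By the
divergence theorem, $|U_0'(R)|\le C/R$. For $R\ge2$, with constants depending on
$u$, we obtain $\fint_{B_R}u\ge-C\log R$. Also
$\fint_{B_R}u_+\le\fint_{B_R}e^u\le C$. Thus $\fint_{B_R}|u|\le C\log R$, and
Theorem~\ref{thm:entire} applies.
\end{proof}

\section{\bf Model profiles and eleven-dimensional counterexamples}\label{sec:examples}

Let $u_0$ be the radial solution of $-\Delta u_0=16e^{u_0}$ in $\R^{10}$ with
$u_0(0)=0$. By the analysis of Joseph and Lundgren \cite{JL}, it satisfies
$u_0<-2\log|x|$, and $u_0+2\log|x|\to0$ at infinity. Thus
$16e^{u_0}<16|x|^{-2}$, and $u_0$ is stable by Hardy's inequality.

The rescalings $u_0(kx)+2\log k$ converge to $-2\log|x|$ in $L^1_{\rm loc}$. So
singular limits as in Theorem~\ref{thm:isolated}, and nonconstant solutions as in
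Theorem~\ref{thm:entire}, both exist.

\begin{proposition}\label{prop:eleven}
In $\R^{11}$ there is a limit of classical stable solutions whose singular set is
a line. There is also a nonradial classical stable solution that satisfies
\eqref{eq:growth}.
\end{proposition}

\begin{proof}
Write $x=(x',x_{11})$. By Fubini's theorem, adding a variable preserves
\eqref{eq:stable}. The solutions $u_0(kx')+2\log k$ are therefore stable, and
they converge to $-2\log|x'|$. The solution $u_0(x')$ has logarithmic growth and
is not radial about any point.
\end{proof}

\begin{remark}
The polynomials $u=-\sum_{i=1}^{10}a_ix_i^2$ with $a_i>0$ are classical stable
solutions with constant $f$. They show that Theorem~\ref{thm:entire} needs a
growth hypothesis. Their asymmetry $\As(u;0,r)$ does not depend on $r$, so
Lemma~\ref{lem:apriori} cannot be improved to a decay estimate that is uniform in
$f$. For these solutions $G\equiv0$, which is why the error in \eqref{eq:key} has
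to be bounded by $G$ itself.
\end{remark}

\begin{remark}
For $n\ge11$ the scaled energy can grow as the radius decreases, so the pinning
argument of Proposition~\ref{prop:pinning} does not apply. Our method does not
decide whether $\dim_{\mathcal H}\Sigma(u)\le n-10$ for every $f\in\Cl$ in those
dimensions.
\end{remark}

\section*{Declarations}
\noindent\textbf{Data.} This work involves no data.

\smallskip
\noindent\textbf{Use of artificial intelligence.} The proofs and the text were
produced by an AI system and have not been refereed.

\end{document}
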